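\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Forced disorder]
{Tilings of space by translates of one tile: \\[1mm]
Forced disorder and continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge 3$, a finite union of unit cubes is constructed
that tiles space by translations, but never with uniform patch frequencies.
Each of its tilings has exponential patch complexity, and its diffraction
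has a continuous part along a suitable sequence of cubes. In particular,
none of these tilings is a regular model set.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the order that is present in tilings by
translates of a single tile. We show that, from dimension three on, one
tile can rule out the statistical regularity which crystals share with
the standard models of quasicrystals.

\smallskip
The background is the periodic tiling conjecture, see \cite{LW}. In its
discrete form, it asserts that a finite set which tiles $\ZZ^d$ by
translations can do so periodically. This is true for $d=1$ \cite{New}
and for $d=2$ \cite{Bha,GT1}. Greenfeld and Tao disproved it for large
$d$ \cite{GT2}, and went on to show that tiling by one tile is
undecidable when the dimension is part of the input \cite{GT3}.
Recently, a counterexample with $d=3$ was given by OpenAI \cite{OAI},
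and Demaine and Langerman \cite{DL} obtained undecidability in that
dimension.

The structures enforced in these works are non-periodic, but highly
ordered. They arise from the $p$-adic Sudoku puzzles of \cite{GT2,GT3},
whose basic solutions depend on an integer only through its valuations
and its last non-zero digits. Such a function is periodic outside a
periodic set of arbitrarily small density. This remains so when a Wang
tiling is simulated, because that tiling is indexed by the valuations.

One is thus led to ask whether the conjecture survives when crystals
are replaced by quasicrystals. Does every tile admit a tiling by a
regular model set? Does it at least admit a tiling with uniform patch
frequencies, or one of subexponential complexity? These questions
concern the border between structured and wild tiling problems, which
is the subject of Greenfeld's survey \cite{Gre}. To our knowledge, they
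have been open for every $d\ge 3$. For several tiles, it is known that
high complexity can be enforced \cite{DLS}. A single tile, however, is
subject to the dilation lemma \cite{GT1}, which imposes long range
correlations on all of its tilings and prevents a direct transfer of
matching rules.

\smallskip
We answer all three questions in the negative. By
Theorem~\ref{main} in Section~\ref{Main}, there is, for each $d\ge 3$,
a tile that admits tilings of $\ZZ^d$ and of $\RR^d$, and for which
\begin{itemize}
\item the hull of every tiling carries uncountably many ergodic measures,
\item every tiling has exponentially many patches of a given radius,
\item no tiling is pure point diffractive along all van Hove sequences.
\end{itemize}
In view of \cite{New,Bha}, dimension three is optimal for tiles of $\ZZ^d$.

The main step is Theorem~\ref{simulation} in Section~\ref{Computation}.
It says that one tile can run a Turing machine on the $p$-adic digits
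of \emph{every} integer, and can display the results at the integers
themselves. The second point is the difficult one. Late stages of a
computation are stored at integers of high valuation, which are rare,
and a typical integer $n$ has no direct access to them. We use two
machines for two different primes, each of which measures its time by
the prime of the other. The result is then passed to $n$ through a
decomposition $n=x+y$. In Section~\ref{Free}, we choose machines for
which the displayed sequence has to contain all patterns on $99$ per
cent of the sites of an interval of any length. This choice is in the
spirit of the Toeplitz sequences of Oxtoby \cite{Oxt} and Williams
\cite{Wil}. The conclusion on diffraction rests on the equivalence of
pure point diffraction and pure point dynamical spectrum \cite{LMS,BL}.

Sections~\ref{Systems}--\ref{Valuations} provide the tools, which are
variants of known ones. Systems of tiling equations and $p$-adic
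Sudoku puzzles come from \cite{GT2,GT3}. The use of two valuations as
coordinates of a plane goes back to Aanderaa and Lewis \cite{AL}, and
was brought to monotiles in \cite{GT3}. Reaching dimension three by an
encoding in a cyclic group is due to \cite{OAI}, see also \cite{DL},
and we claim no priority for the encoding in Section~\ref{Puzzles}.
As we need specific versions of these tools, we prove them in full.

\section{Systems of tiling equations}\label{Systems}

In this section, we fix some notation and merge several tiling
equations into one.

\smallskip
For subsets $A,E$ of an Abelian group $\varGamma$, we write
$A\oplus E=\varGamma$ if each element of $\varGamma$ has exactly one
representation $a+e$ with $a\in A$ and $e\in E$. A \emph{system} is a
finite family of such equations, with given non-empty finite sets $E$
and a common unknown $A$. A \emph{polycube} is a set $F+[0,1]^d$ with
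$F\subset\ZZ^d$ finite; it need not be connected. A \emph{tiling set}
for it is a set $\varLambda\subset\RR^d$ such that its translates by
$\varLambda$ cover $\RR^d$ and have disjoint interiors. For
$\varLambda\subset\ZZ^d$, this means $\varLambda\oplus F=\ZZ^d$.

The following lemma combines the stacking of \cite{GT2} with a rigid
tile, compare \cite{Gol,GT2,MSS}.

\begin{lemma}\label{merge}
For every system in $\ZZ^d$ with $d\ge 2$, there are $N\in\NN$ and a
polycube whose tiling sets are precisely the sets $v+NA$, where
$v\in\RR^d$ and $A$ solves the system.
\end{lemma}
\begin{proof}
Let $E_0,\dots,E_k$ be the sets of the system, and put $m=k+2d$. For
$1\le j\le m$, take a box $R_j$ with integer vertices and side lengths
$j,\,m+1-j,\,1,\dots,1$. No translate of one of these boxes fits into
another. For large $N$, place them inside $[0,N]^d$, at positive
distance from each other and from the boundary. The closure of the
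rest of the cube is called the \emph{body}. Let $u_{k+1},\dots,u_m$ be
the unit coordinate vectors and their negatives. Let the \emph{frame}
$R_0$ be the union of the body and the boxes $R_j+Nu_j$ with $j>k$.
The translates of $R_0,\dots,R_k$ by $N\ZZ^d$ together tile $\RR^d$.
Our polycube is $\bigcup_{j=0}^{k}(NE_j+R_j)$, and $v+NA$ is clearly a
tiling set when $A$ solves the system.

Conversely, let $\varLambda$ be a tiling set, and cut all tiles into
bodies and boxes. These pieces have connected interiors. Hence, a piece
that enters a cavity $w+R_j$ of a body lies inside that cavity, and
must be the box $w+R_j$ itself. For $j>k$, this box belongs to a frame
at position $w-Nu_j$. Starting from one frame, at $v$ say, we thus find
copies of $R_0,\dots,R_k$ at all points of $v+N\ZZ^d$. They leave no
room for further pieces. So, for each $j\le k$, the sums in
$\varLambda+NE_j$ are distinct and exhaust $v+N\ZZ^d$, which is the
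claim.
\end{proof}

\section{Line puzzles}\label{Puzzles}

We now introduce the constraints that we shall work with, and express
them by tiling equations.

\begin{definition}
A {\em line puzzle} consists of surjective linear forms
$L_i\colon\ZZ^2\to\ZZ$ and finite alphabets $\varSigma_i$, indexed by a
finite set $I$ with $|I|\ge2$, together with a {\em rule}
$S\subset\prod_i\varSigma_i$. Some indices are {\em marked}. For these,
$L_i(x,y)=x$ and $\varSigma_i=\FF_{p_i}$, with distinct primes $p_i\ge5$.

A {\em solution} is a family of functions $g_i\colon\ZZ\to\varSigma_i$
with $(g_i(L_iz))_{i\in I}\in S$ for all $z\in\ZZ^2$. It is {\em proper}
if $g_i$ is non-constant for all marked $i$, and {\em standard} if
$g_i(x)=x \bmod p_i$ for all marked $i$.
\end{definition}

Solutions form a compact space, on which $\ZZ^2$ acts by translation
of $z$.

\begin{prop}\label{encode}
Let a line puzzle with a standard solution be given. Then, there are a
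finite cyclic group $G$ and a solvable system in $\ZZ^2\times G$, each
solution $A$ of which yields a proper solution $(g_i)$ of the puzzle.
Here, $g_i(L_iz)$ is a fixed, translation invariant function of the
subset $\{\gamma : (z,\gamma)\in A\}$ of $G$.
\end{prop}
\begin{proof}
\emph{Step 1: The group.}
Write $\langle r_1,r_2\rangle=\NN_0r_1+\NN_0r_2$. We use a finite
number of \emph{channels}. Each has an alphabet $\varSigma$, a primitive
vector $h\in\ZZ^2$, a period $M\in\NN$, and moduli $r_1,r_2$ and
$a_\sigma$ for $\sigma\in\varSigma$, all larger than $1$.

For each marked index, with prime $p$, there is a \emph{seed channel}
with $\varSigma=\{1,2\}$, $h=(1,0)$ and $M=p$. Put
$C_1=\{0,1\}\subset\FF_p$ and $C_2=\FF_p\setminus C_1$. We require
\begin{equation}\label{seed}
  |C_\sigma|\,a_\sigma\in\langle r_1,r_2\rangle
  \quad\text{and}\quad
  p\,a_\sigma\notin\langle r_1,r_2\rangle
  \qquad(\sigma=1,2).
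\end{equation}
For each $i\in I$, there is an \emph{ordinary channel} with
$\varSigma=\varSigma_i$, $M=1$ and $h$ a generator of $\ker L_i$. Here,
we require $a_\sigma\in\langle r_1,r_2\rangle$ for all $\sigma$. All
moduli of all channels, and the marked primes, are to be pairwise
coprime. This can be arranged by applying Lemma~\ref{moduli} of the
appendix to the seed channels one after the other, and then taking new
primes with $a_\sigma>r_1r_2$ for the ordinary ones.

For each channel, put $a=\prod_\sigma a_\sigma$ and
\[
  B=\ZZ/r_1\times\ZZ/r_2,\qquad H=\ZZ/(Ma^2),\qquad
  K=H/aH=\textstyle\prod_\sigma\ZZ/a_\sigma .
\]
The cosets of the first factor of $B$ are called \emph{rows}, and those
of the second \emph{columns}. When several channels occur, we
distinguish them by an index $c$. The group $G=\prod_c(H_c\times B_c)$
is cyclic. Put $\varGamma=\ZZ^2\times G$, $V_c=a_cH_c\times B_c$ and
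$V=\prod_cV_c$.

\smallskip
\emph{Step 2: Graphs.}
The first equation is $A\oplus V=\varGamma$. It says that $A$ has one
point in the fibre above each $(z,\kappa)\in\varGamma/V=
\ZZ^2\times\prod_cK_c$. Denote the coordinates of this point by
$\eta_c(z,\kappa)\in H_c$, which is a lift of $\kappa_c$, and
$\varphi_c(z,\kappa)\in B_c$.

Let $W$ be the subgroup of $V$ on which the $B_c$-coordinate vanishes,
and let $t\in\varGamma\setminus V$ have $B_c$-coordinate zero.
Inspecting one fibre at a time, we see that the equation with the set
$(V\setminus W)\cup(W+t)$ holds if and only if $\varphi_c$ is invariant
under the class of $t$. By equations of this kind, we demand that
\begin{equation}\label{invariance}
  \varphi_c(z,\kappa)=\varphi_c(z,\kappa_c)
  =\varphi_c(z+M_ch_c,\kappa_c).
\end{equation}
Call a symbol $\sigma$ of channel $c$ \emph{active} at $z$ if
$\varphi_c(z,\cdot)$ depends on the coordinate in $\ZZ/a_\sigma$. This
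is a translation invariant property of $\{\gamma:(z,\gamma)\in A\}$.

\smallskip
\emph{Step 3: Exclusion.}
Take $m\ge2$ distinct channels, label them by $c\in\ZZ/m$, and pick a
symbol $\sigma_c$ in each. Let $u_c\in H_c$ be a lift of a generator of
the factor $\ZZ/a_{\sigma_c}$ of $K_c$. Writing $\beta_c$ for the
$B_c$-coordinate of $v$, consider the set
\[
  \Big\{\,v+\sum_{c\in\ZZ/m}\mathbf 1[\beta_{c+1}=0]\,u_c \,:\, v\in V\Big\}.
\]
It is invariant under all groups $aH$, and under the groups $B$ of the
remaining channels. So, its equation holds if and only if, for all
$(z,\kappa)$, the map
\[
  (\beta_c)_c\longmapsto
  \big(\beta_c+\mathbf 1[\beta_{c+1}=0]\,\delta_c\big)_c\, ,\qquad
  \delta_c=\varphi_c(z,\kappa_c-u_c)-\varphi_c(z,\kappa_c),
\]
is bijective. If some $\delta_c$ vanishes, one recovers
$\beta_c,\beta_{c-1},\dots$ in turn from the image, and the map is
bijective. If none vanishes, the preimages of $0$ correspond to the
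ways of letting zero and non-zero entries alternate around $\ZZ/m$.
Their number is $0$ or $2$. Since the $\kappa_c$ vary independently,
the equation says precisely that the $\sigma_c$ are never all active at
the same $z$.

We exclude in this way each word outside $S$ in the ordinary channels.
For each marked index, we also exclude each pair of a symbol $\sigma$
of its seed channel and a symbol outside $C_\sigma$ of its ordinary
channel.

\smallskip
\emph{Step 4: Activation.}
Fix a channel and drop its index. Define $b\colon B\to B$ by
$b(0,1)=(0,0)$, $b(1,0)=(1,1)$, and $b(j)=j$ otherwise. The preimage of
a row has $r_1$ elements, and that of a column has $r_2$. By the Chinese
remainder theorem, there are multiples $n_j$ of $Ma^2$, for $j\in B$,
that run through $\ZZ/r_1$ on the preimage of each row and through
$\ZZ/r_2$ on the preimage of each column. Let $T$ be a complete residue
system modulo $Ma$ consisting of multiples of $r_1r_2$. The points
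\[
  \big((t+n_j)h,\;t,\;b(j)\big)\in\ZZ^2\times H\times B,
  \qquad (t,j)\in T\times B,
\]
are distinct. Add to them the product of the groups $V_c$ of all other
channels, and impose the equation of the resulting set. By
\eqref{invariance}, it holds if and only if, for all $(z,\kappa)$,
\begin{equation}\label{activation}
  (t,j)\longmapsto\big(\eta(z-(t+n_j)h,\kappa-t)+t,\;
  \varphi(z-th,\kappa-t)+b(j)\big)
\end{equation}
is a bijection from $T\times B$ onto the relevant coset of $aH\times B$.
This is done for every channel, and completes the system.

\smallskip
\emph{Step 5: From the system to the puzzle.}
Let $A$ solve the system. Fix a channel and $(z,\kappa)$, and let
$\lambda(\beta)$ count the $t\in T$ with $\varphi(z-th,\kappa-t)=\beta$.
The second coordinate in \eqref{activation} takes every value $Ma$
times. By the definition of $b$, this means
\[
  \lambda(\beta)-\lambda(\beta-(1,0))-\lambda(\beta-(0,1))
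  +\lambda(\beta-(1,1))=0\qquad(\beta\in B).
\]
Any function $\lambda\colon B\to\NN_0$ with this property has the form
$\lambda_1(\beta_1)+\lambda_2(\beta_2)$. After normalising to
$\min\lambda_1=0$, both summands take values in $\NN_0$. So, the sum of
its values lies in $\langle r_1,r_2\rangle$.

Suppose that some symbols are inactive on all of $z+\ZZ h$, and let
$a'$ be the product of their moduli. The residues of $t\in T$ modulo
$M$ and modulo the $a_\sigma$ vary independently, so all values of
$\lambda$ are divisible by $a'$. Applying the above to $\lambda/a'$
gives $Ma/a'\in\langle r_1,r_2\rangle$.

As $1\notin\langle r_1,r_2\rangle$, each ordinary channel has an active
symbol at each $z$. Let $g_i(L_iz)$ be the first one in some fixed
order. This is well defined by \eqref{invariance}, and gives a solution
by Step~3. By \eqref{seed}, both symbols of a seed channel are active
somewhere. So, a marked $g_i$ takes values in $C_1$ and in $C_2$, and
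the solution is proper.

\smallskip
\emph{Step 6: From the puzzle to the system.}
Let $(g_i)$ be a standard solution. Fix a channel and a linear form
$n\colon\ZZ^2\to\ZZ$ with $n(h)=1$, taking $n(x,y)=x$ for a seed
channel. For each line $z+\ZZ h$, we construct a map
$\varPhi\colon\ZZ/M\times K\to B$ and a partition of its domain into
\emph{blocks}, each of which is mapped bijectively onto a row or a
column.

For an ordinary channel, let $\sigma=g_i(L_iz)$. Split $\ZZ/a_\sigma$
into sets of size $r_1$ or $r_2$, and map each onto a row or a column.
For a seed channel, do the same with $C_1\times\ZZ/a_1$ and with
$C_2\times\ZZ/a_2$, using \eqref{seed}. In both cases, $\varPhi$ ignores
the remaining coordinates of $K$, and the blocks arise by fixing them.

Enumerate each block by $\ZZ/r_1$ or $\ZZ/r_2$. For $k\in\ZZ$, let
$\varTheta(k,w)$ be the element with number $k$ in the block of $w$,
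viewed in $\ZZ/(Ma)\simeq\ZZ/M\times K$. With $n=n(z)$ and $\kappa\in K$, put
\[
  \varphi(z,\kappa)=\varPhi(n,\kappa),\qquad
  \eta(z,\kappa)=n+[\kappa-n]+a\,\varTheta\big(n,(n,\kappa)\big),
\]
where $[\,\cdot\,]$ is the representative in $\{0,\dots,a-1\}$. Then,
$\eta$ lifts $\kappa$, and \eqref{invariance} holds. In an ordinary
channel, only $g_i(L_iz)$ can be active at $z$. In a seed channel,
$\sigma$ can be active at $(x,y)$ only if $x\bmod p\in C_\sigma$. So,
the equations of Steps 2 and 3 hold.

It remains to check \eqref{activation}. As $t$ runs through $T$,
the point $w=(n-t,\kappa-t)$ runs through $\ZZ/M\times K$. Since
$r_1r_2\mid t$ and $Ma^2\mid n_j$, the map \eqref{activation} becomes
\[
  (w,j)\longmapsto\big(n+[\kappa-n]+a\,\varTheta(n-n_j,w),\;
  \varPhi(w)+b(j)\big).
\]
The first coordinate determines the block of $w$. Suppose that
$\varPhi$ maps this block onto a row, the case of a column being the
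same. Then, the first coordinate also determines $n_j\bmod r_1$, and
the second determines the row of $b(j)$. This fixes $j$, hence
$\varPhi(w)$, hence $w$. The map is thus injective, and bijective by
counting.
\end{proof}

\section{Valuations}\label{Valuations}

The purpose of this section is to let the rule of a puzzle refer to
the $p$-adic valuations $\nu_p$ of its arguments. We use a version of
the Sudoku puzzle of \cite{GT2,GT3}.

\smallskip
Let $p\ge7$ be prime. For $n\ne0$, put
$\ld(n)=np^{-\nu_p(n)}\bmod p$. This last non-zero digit is also
defined for non-zero classes modulo $p^2$. For $z=(x,y)$, put
\[
  Dz=y-x\qquad\text{and}\qquad L_jz=x+j\,Dz\quad(0\le j<p^2).
\]
The \emph{$p$-adic puzzle} has the symbols $\alpha(x)$, $\beta(y)$,
$\gamma(y-x)$ in $\FF_p$, where $\alpha$ is marked, and $s_j(L_jz)$ in
$\FF_p^\times$. Its rule demands that $\gamma=\beta-\alpha$, and that
there is a \emph{witness}. By this, we mean a vector $v\in(\ZZ/p^2)^2$,
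not divisible by $p$, such that
\begin{itemize}
\item $s_j=\ld(L_jv)$ whenever $L_jv\ne0$,
\item $v\equiv(\alpha,\beta)\bmod p$ whenever $(\alpha,\beta)\ne(0,0)$.
\end{itemize}
For any witness, $j\mapsto L_jv\bmod p$ is a non-zero affine function
on $\FF_p$, so has at most one zero.

\begin{lemma}\label{sudoku}
For every proper solution of the $p$-adic puzzle, there is a
$\lambda\in\FF_p^\times$ such that, for each $k\ge1$, some translate of
the solution satisfies
\begin{equation}\label{level}
  \alpha(n)=\beta(n)=\lambda n \ \text{ for all } n,\qquad
  s_j(n)=\lambda\ld(n)\ \text{ for all } j \text{ and all } n\notin p^k\ZZ .
\end{equation}
\end{lemma}
\begin{proof}
Comparing the rule at $(x,y)$ and at $(x+1,y+1)$ shows that $\alpha$
and $\beta$ are affine with a common slope $\lambda$, which is non-zero
by properness. The rule is invariant under multiplication by
$\FF_p^\times$, so we may assume $\lambda=1$. After a translation,
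\eqref{level} holds for $k=1$. Assume it for some $k$, and put
$t_j(n)=s_j(p^kn)$.

Fix $0\le i<p$. For $X,Y\in\ZZ$ with $p\nmid Y$, consider the point $z$
with $L_iz=p^kX$ and $Dz=p^{k-1}Y$, and a witness $v$ there. For
$j\not\equiv i\bmod p$, we know that $s_j(L_jz)=(j-i)Y$. So, the affine
functions $L_jv$ and $(j-i)Y$ of $j\in\FF_p$ agree at $p-2$ points, and
are equal. Write $L_iv=p(X+c)$ with $c=c(X,Y)\in\FF_p$. For $0\le m<p$
and $n=X+mY$, the rule now gives
\begin{equation}\label{line}
  t_{i+pm}(n)=n+c(X,Y),\quad\text{unless } n+c(X,Y)=0 \text{ in }\FF_p.
\end{equation}
Think of the pairs $(m,X+mY)$ as a line with constant $c(X,Y)$. By
\eqref{line}, two lines through $(m,n)$ have the same constant, unless
one of the constants is $-n$.

Let $c=c(X,1)$ and $c'=c(X+1,1)$. As $p\ge7$, there is an
$m\in\{0,\dots,p-2\}$ such that, for $n=X+m$, neither $-n$ nor $-n-2$
equals $c$ or $c'$. The line of slope $2$ through $(m,n)$ and
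$(m+1,n+2)$ meets both lines. Its constant lies in
$\{c,-n\}\cap\{c',-n-2\}$, which forces $c=c'$. So, all lines of slope
$1$ have the same constant $c_i$. Consequently, for $j\equiv i\bmod p$,
we have $t_j(n)=n+c_i$ whenever the right hand side is non-zero.

The rule at $z=(p^kX,p^kX)$ shows that $i\mapsto X+c_i$ agrees with a
non-zero affine function wherever both are non-zero. Choose $X$ such
that $X+c_i=0$ for at most one $i$. Then, $i\mapsto c_i$ is affine
outside a set of at most two points. A translation by $p^ku$ preserves
\eqref{level} and adds $L_iu$ to $c_i$. So, we may assume that $c_i=0$
with at most two exceptions. Now, choose $X\not\equiv0$ with
$X+c_i\ne0$ for all $i$. The corresponding affine function equals $X$
at $p-3$ points, hence everywhere. Thus, all $c_i$ vanish, which is
\eqref{level} for $k+1$.
\end{proof}

Call a solution \emph{centred} if \eqref{level} holds for all $k$.
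Consider the three relations
\begin{equation}\label{tests}
  \nu_p(y)=\nu_p(x),\qquad \nu_p(y-x)=\nu_p(x),\qquad
  \nu_p(y)=\nu_p(x)+1 .
\end{equation}
A witness $v=(v_1,v_2)$ \emph{confirms} the first, second or third of
them if $v_1$ is a unit and, respectively, $v_2$ is a unit, $v_2-v_1$
is a unit, or $v_2$ is $p$ times a unit.

\begin{lemma}\label{witness}
In a centred solution, let one of the relations \eqref{tests} hold at
$z=(x,y)$ with $x\ne0$. Then, every witness at $z$ confirms it.
\end{lemma}
\begin{proof}
Again, assume $\lambda=1$. The vector $u=p^{-\nu_p(x)}z$ is integral
and not divisible by $p$. Modulo $p$, the functions $L_ju$ and $L_jv$
of $j$ agree wherever both are non-zero, so $v\equiv u\bmod p$. This
settles the first two relations. For the third, note that
$L_{1+pm}u/p=u_2/p+m\,Du$, and likewise for $v$. These two functions of
$m\in\FF_p$ have the same non-zero slope, and agree wherever both are
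non-zero. So, $v_2\equiv u_2\bmod p^2$.
\end{proof}

\section{Relating tilings and computations}\label{Computation}

We can now make a system of tiling equations compute with the digits
of all integers.

\smallskip
A \emph{machine in base $p$} is a deterministic Turing machine $\cM$
with one tape, indexed by $\NN_0$. Initially, the tape holds a sequence
$\xi\in\{0,\dots,p-1\}^{\NN_0}$ and the head is at $0$. There are two
halting states, $0$ and $1$, in which the configuration stays constant.
We write $\cM(\xi)=c$ if $\cM$ halts in state $c$. The state and the
head position at time $k$ depend only on the first $k$ digits of $\xi$.

\begin{definition}
A {\em $p$-adic labelling} is a map
$\theta\colon\ZZ\to\{0,\dots,p-1\}^{\NN_0}$ such that, for $n\ne n'$,
the first index at which $\theta(n)$ and $\theta(n')$ differ is
$\nu_p(n-n')$.
\end{definition}

The $p$-adic expansion is an example. For any labelling, the first $m$
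digits give a bijection from $\ZZ/p^m$ onto the words of length $m$.

\begin{theorem}\label{simulation}
Let $d\ge3$, and let $\cM_1,\cM_2$ be machines in the bases $p_1=7$ and
$p_2=11$. Then, there are a system in $\ZZ^d$, with a non-empty space
$\cX\subset\{0,1\}^{\ZZ^d}$ of solutions, and a continuous function
$\psi\colon\cX\to\{0,1\}$ such that the following holds for every
$A\in\cX$.
\begin{itemize}
\item[\rm (a)] The value $\psi(A-w)=f_A(w_1)$ depends only on the first
  coordinate of $w\in\ZZ^d$.
\item[\rm (b)] There are a sequence $f$ in the shift orbit closure of
  $f_A$ and $p_j$-adic labellings $\theta_j$ such that $f(n)=c$ whenever
  $\cM_1(\theta_1(n))=\cM_2(\theta_2(n))=c$.
\end{itemize}
\end{theorem}

As a preparation, we recall the local description of a computation.
Let $\varDelta(i,k)$ be the content of cell $i$ at time $k$, including
the state if the head is there, and let it be a border symbol for
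$i<0$. The \emph{diagram} of $\xi$ is the array of triples
\[
  C_\xi(i,k)=\big(\varDelta(i-2,k),\varDelta(i-1,k),\varDelta(i,k)\big),
  \qquad (i,k)\in\NN_0^2 .
\]
Note that $C_\xi(i,k)$ depends only on $\xi_0,\dots,\xi_{i+k}$. Among
all arrays $C$ of triples, the diagrams are characterised by three
kinds of conditions. The \emph{horizontal} one says that $C(i,k)$ and
$C(i+1,k)$ overlap correctly. The \emph{vertical} one says that the
middle entry of $C(i,k+1)$ results from $C(i,k)$ by one step of the
machine. The \emph{boundary} conditions say that the first two entries
are border symbols if $i=0$, and that the last entry is an input digit
if $k=0$, with the head in its initial state for $i=0$ and without head
otherwise. A triple \emph{shows} $c$ if its last entry carries the head
in the halting state $c$.

\begin{proof}[Proof of Theorem~$\ref{simulation}$]
\emph{Step 1: The puzzle.}
Put $q_1=13$ and $q_2=17$. We take the symbols of the $\ell$-adic
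puzzles for all $\ell\in\{p_1,p_2,q_1,q_2\}$, and add one layer of
symbols for each machine. The rule demands the four conditions
$\gamma=\beta-\alpha$, and the existence of four witnesses for which
(R1)--(R7) below hold. In these conditions, a relation of the form
\eqref{tests} stands for its confirmation by the respective witness,
and $\ell\mid x$ stands for the vanishing of the respective $\alpha$.
In this way, the rule is a condition on finitely many symbols.

To describe the layer of $\cM_j$, put $(p,q,r)=(p_j,q_j,p_{3-j})$. For
$n\ne0$, let
\[
  \pos(n)=\big(\nu_q(n),\nu_r(n)\big),\qquad
  \varepsilon(n)=\sgn\big(\nu_p(n)-\nu_q(n)-\nu_r(n)\big).
\]
The layer has symbols $e(x)$, $e'(y)$, $e''(y-x)$ in $\{-1,0,1\}$, and
triples $\tau(x)$, $\tau'(y)$. We require:
\begin{itemize}
\item[(R1)] If the valuations of $y$ at $p,q,r$ exceed those of $x$ by
  $(0,0,0)$, $(1,1,0)$ or $(1,0,1)$, then $e'=e$.
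\item[(R2)] If $y-x$ and $x$ have the same valuations at $p,q,r$, then
  $e''=e$.
\item[(R3)] If $pq\nmid x$ and $pr\nmid x$, then
  $e=\mathbf 1[p\mid x]-\mathbf 1[q\mid x\text{ or }r\mid x]$.
\item[(R4)] The triple $\tau$ obeys the boundary conditions for the
  place $\pos(x)$. These depend only on whether $q$ and $r$ divide $x$.
\item[(R5)] Let $\pos(y-x)=\pos(x)$ and $e''=1$. If
  $\pos(y)=\pos(x)$, then $\tau'=\tau$. If $\pos(y)-\pos(x)$ is $(1,0)$
  or $(0,1)$, then $(\tau,\tau')$ obeys the horizontal or the vertical
  condition, respectively.
\item[(R6)] If $\pos(y-x)=\pos(x)=\pos(y)$, $r\nmid x$ and $e''=0$, then
  the last entries of $\tau$ and $\tau'$ hold different digits.
\end{itemize}
Finally, there is an output symbol $f(x+y)\in\{0,1\}$, which couples
the two layers:
\begin{itemize}
\item[(R7)] If $\tau(x)$ of the first layer and $\tau'(y)$ of the
  second both show $c$, then $f(x+y)=c$.
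\end{itemize}

\smallskip
\emph{Step 2: A standard solution.}
In the $\ell$-adic puzzles, let $\alpha,\beta,\gamma$ be reduction
modulo $\ell$, and $s_j=\ld$. In each layer, put
$e=e'=e''=\varepsilon$ and $\tau(n)=\tau'(n)=C_{\xi}(\pos(n))$, where
$\xi$ is the $p$-adic expansion of $n$. Values that are undefined at
$0$ are chosen arbitrarily. To define $f(n)$, run $\cM_1$ and $\cM_2$
on the two expansions of $n$, and take the output of the one that
halts first. Prefer $\cM_1$ in case of a tie, and put $f(n)=0$ if
neither halts.

Let $z=(x,y)$ be a point at which none of our forms vanishes. As the
witness for $\ell$, take $z$ divided by the largest possible power of
$\ell$. It confirms precisely the true relations. Conditions
(R1)--(R4) are then clear. In (R5), with $\pos(x)=(i,k)$, we have
$x\equiv y\bmod p^{i+k+1}$, so both triples belong to the diagram of
$y$. In (R6), we have $k=0$ and $\nu_p(y-x)=i$, so the digits with
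index $i$ differ.

In the situation of (R7), $\cM_1$ has halted on $x$ by time
$k_1=\nu_{p_2}(x)$, and $\cM_2$ has halted on $y$ by time
$k_2=\nu_{p_1}(y)$, both with output $c$. For $n=x+y$ and
$k=\min(k_1,k_2)$, we have
\[
   n\equiv x \bmod p_1^{k}\qquad\text{and}\qquad n\equiv y\bmod p_2^{k}.
\]
Up to time $k$, the machines thus pass through the same states on $n$
as they do on $x$ and on $y$, respectively. At least one of them has
halted by then, and neither has halted with an output other than $c$.
Hence, $f(n)=c$.

So, the rule holds outside finitely many lines. Translate by multiples
of a vector in $p_1p_2q_1q_2\ZZ^2$ that is parallel to none of them.
Any accumulation point is a standard solution.

\smallskip
\emph{Step 3: Arbitrary proper solutions.}
Property \eqref{level} is preserved under translation by $p^k\ZZ^2$.
By Lemma~\ref{sudoku}, the Chinese remainder theorem and compactness,
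the orbit closure of any proper solution thus contains one that is
centred for all four primes. We analyse the latter. By
Lemma~\ref{witness}, it satisfies (R1)--(R7) in their literal sense
whenever $x\ne0$.

Fix a layer. We use (R1) at $(x,x)$, $(x,pqx)$ and $(x,prx)$, and (R2)
at $(x,2x)$. This gives $e=e'=e''$ on $\ZZ\setminus\{0\}$, and
invariance under multiplication by $pq$ and by $pr$. Together with
(R3), all three functions equal $\varepsilon$ there.

For $a\in\ZZ$ and $i,k\ge0$, consider the non-empty set
\[
  X(a;i,k)=\{n\ne0 : \pos(n)=(i,k),\ n\equiv a\bmod p^{i+k+1}\}.
\]
Given $n_1,n_2$ in this set, it contains an $n$ whose last non-zero
digits in the bases $q$ and $r$ differ from those of both. Then,
$\pos(n-n_m)=(i,k)$ and $\varepsilon(n-n_m)=1$ for $m=1,2$. By (R5) at
$(n_m,n)$ and at $(n,n_m)$, the functions $\tau$ and $\tau'$ are constant
on $X(a;i,k)$, with a common value $C^a(i,k)$.

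In the same way, we can pick $x\in X(a;i,k)$ and $y$ in $X(a;i+1,k)$,
or in $X(a;i,k+1)$, such that $\pos(y-x)=(i,k)$. Then, (R4) and (R5)
show that $C^a$ is the diagram of some sequence $\theta(a)$. Its digit
with index $i$ is read off from $C^a(i,0)$, and depends only on
$a\bmod p^{i+1}$. If $\nu_p(a-a')=i$, pick $x\in X(a;i,0)$ and
$y\in X(a';i,0)$ with $\pos(y-x)=(i,0)$. Then, $\varepsilon(y-x)=0$, and
(R6) gives $\theta(a)_i\ne\theta(a')_i$. So, $\theta$ is a $p$-adic
labelling, and
\begin{equation}\label{diagram}
  \tau(n)=\tau'(n)=C_{\theta(n)}(\pos(n))\qquad(n\ne0).
\end{equation}

Let $\theta_1,\theta_2$ be the labellings of the two layers. Suppose
that, by time $k$, both $\cM_j$ have halted on $\theta_j(n)$ with
output $c$, their heads being at $i_j$. By the Chinese remainder
theorem, we can write $n=x+y$ with
\[
  \nu_{q_1}(x)=i_1,\qquad \nu_{p_2}(x)=k,\qquad
  \nu_{q_2}(y)=i_2,\qquad \nu_{p_1}(y)=k .
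\]
Then, $\theta_1(x)$ and $\theta_1(n)$ share their first $k$ digits, and
so do $\theta_2(y)$ and $\theta_2(n)$. Now, \eqref{diagram} and (R7)
give $f(n)=c$.

\smallskip
\emph{Step 4: The system.}
Proposition~\ref{encode} turns our puzzle into a solvable system in
$\ZZ^2\times\ZZ/Q$, for some $Q$. Let
$\pi(w)=(w_1,w_2,w_3\bmod Q)$ for $w\in\ZZ^d$, and lift each set of the
system bijectively along $\pi$. For each of $d-2$ generators $u$ of
$\ker\pi$, add a copy of one lifted set in which a single point has
been moved by $u$. Given the equation of the original set, that of the
copy says $A+u=A$. So, the solutions in $\ZZ^d$ are precisely the
preimages of the old ones, compare \cite{MSS}. Let $\psi(A)$ be the
output symbol at $z=0$. Then, $\psi$ is continuous, and $\psi(A-w)$ is
the output at $w_1+w_2$. A unimodular change of coordinates gives (a),
and Step~3 gives (b).
\end{proof}

\section{Free positions}\label{Free}

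Theorem~\ref{simulation} gives no control over the labellings. We
therefore need machines that produce disorder for all of them.

\smallskip
For $p\in\{7,11\}$, fix a computable list of \emph{tasks}
$(w_j,c_j)_{j\ge1}$, where $w_j$ is a word of at most $j$ digits and
$c_j\in\{0,1\}$, such that each pair of a word and a bit occurs
infinitely often. Task $j$ \emph{fires} on $\xi$ if $\xi$ begins with
$w_j$ and vanishes on the interval $I_j=[j^2,(j+1)^2)$. Our machine in
base $p$ tests the tasks in order, and halts with output $c_j$ at the
first one that fires. From now on, $\cX$ and $\psi$ belong to these two
machines.

\begin{prop}\label{free}
Let $A\in\cX$ and $L\in\NN$. There is a set $P\subset\{0,\dots,L-1\}$
with $|P|\ge0.99\,L$ such that, for every $b\in\{0,1\}^P$, some
$n\in\ZZ$ satisfies $f_A(n+t)=b_t$ for all $t\in P$.
\end{prop}
\begin{proof}
It suffices to treat the sequence $f$ of Theorem~\ref{simulation}(b),
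since all of its words occur in $f_A$. Choose $J$ with $7^J>L$. The
tasks $j<J$ involve only the first $J^2$ digits. Fix $t$, and let $a$
be uniformly distributed modulo $77^{J^2}$. The probability that one of
these tasks fires on $\theta_1(a+t)$ or on $\theta_2(a+t)$ is at most
\[
  \sum_{j\ge1}\big(7^{-2j-1}+11^{-2j-1}\big)<0.01 .
\]
So, for some $a$, the set $P$ of all $t\in\{0,\dots,L-1\}$ for which
this does not happen has at least $0.99\,L$ elements.

Let $b\in\{0,1\}^P$, and consider one of the two primes $p$, with
labelling $\theta$ and machine $\cM$. The prefixes $u_t$ of length
$J^2$ of the sequences $\theta(a+t)$ are distinct, because $p^{J^2}>L$.
For each $t\in P$, choose a task $j(t)\ge J$ that equals $(u_t,b_t)$.
We define integers $a_J=a,a_{J+1},\dots$ with
$a_{j+1}\equiv a_j\bmod p^{j^2}$. At each step, there are $p^{2j+1}$
choices for $a_{j+1}$ modulo $p^{(j+1)^2}$. For each $t$, exactly one of
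them makes $\theta(a_{j+1}+t)$ vanish on $I_j$.

If $j=j(t)$, we make this choice. Then, task $j$ fires for $t$, and for
no other element of $P$, as the prefixes differ. If $j$ is not of this
form, we make a choice for which it fires for no $t\in P$. This is
possible since $p^{2j+1}>L$. After finitely many steps, we have a
residue class modulo a power of $p$ whose elements $n$ satisfy
$\cM(\theta(n+t))=b_t$ for all $t\in P$. The classes for the two primes
intersect, and any $n$ in both has $f(n+t)=b_t$ for all $t\in P$.
\end{proof}

\section{The main result}\label{Main}

It remains to translate Proposition~\ref{free} into the language of
point sets.

\smallskip
Let $\varLambda\subset\RR^d$ be a Delone set of finite local
complexity. Its \emph{hull} $\varOmega$ is the closure of its
translation orbit in the local topology. Let $P_\varLambda(r)$ be the
number of distinct sets $(\varLambda-x)\cap[-r,r]^d$ with
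$x\in\varLambda$. The \emph{autocorrelation} of $\varLambda$ along a
sequence of cubes $B_n$, with sides tending to infinity, is the vague
limit of $|B_n|^{-1}\sum_{x,y\in\varLambda\cap B_n}\delta_{x-y}$, if it
exists. Its Fourier transform is the \emph{diffraction} along $(B_n)$.
We use two known facts.
\begin{itemize}
\item[(F1)] The set $\varLambda$ has uniform patch frequencies if and
  only if $\varOmega$ is uniquely ergodic \cite{LMS,Sch}.
\item[(F2)] Let $m$ be an ergodic probability measure on $\varOmega$.
  Then, $m$-almost all elements of $\varOmega$ have the same
  autocorrelation $\gamma_m$ along $[-n,n]^d$. The measure
  $\widehat{\gamma_m}$ is pure point if and only if $L^2(\varOmega,m)$
  is spanned by eigenfunctions; see \cite[Thms.~5 and 7]{BL}, and also
  \cite{LMS}.
\end{itemize}

\begin{theorem}\label{main}
For each $d\ge3$, there are a finite set $F$ that tiles $\ZZ^d$ by
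translations and a constant $c>0$ such that every tiling set
$\varLambda\subset\RR^d$ of $F+[0,1]^d$ is a Delone set of finite local
complexity with the following properties.
\begin{itemize}
\item[\rm (a)] The hull of $\varLambda$ carries uncountably many ergodic
  probability measures. In particular, $\varLambda$ does not have
  uniform patch frequencies.
\item[\rm (b)] One has $P_\varLambda(r)\ge2^{cr}$ for all large $r$.
\item[\rm (c)] Some ergodic measure on the hull does not have pure point
  dynamical spectrum. Along some sequence of cubes, the diffraction of
  $\varLambda$ exists and has a non-zero continuous part.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{merge} to the system of Section~\ref{Free}. The
resulting set $F$ tiles $\ZZ^d$, because $\cX\ne\varnothing$. Any tiling
set has the form $\varLambda=v+NA$ with $A\in\cX$, so is a Delone set of
finite local complexity.

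Let $X$ be the closure of the $\ZZ^d$-orbit of $A$, and $Y$ the shift
orbit closure of $f_A$. The map $A'\mapsto f_{A'}$ is a factor map from
$X$ onto $Y$, where $\ZZ^d$ acts on $Y$ through the first coordinate.
Each ergodic measure $\nu$ on $Y$ lifts to an ergodic measure $\mu$ on
$X$. Indeed, its invariant lifts form a non-empty compact convex set,
and any extreme point will do. Moreover, $(A',u)\mapsto u+NA'$ is a
Borel bijection from $X\times[0,N)^d$ onto $\varOmega$. It carries the
product of $\mu$ and normalised Lebesgue measure to an ergodic measure
$m_\nu$ for $\RR^d$. Under translation by $(-N,0,\dots,0)$, the space
$(\varOmega,m_\nu)$ has $(Y,\nu)$ as a factor, by a map that does not
depend on $\nu$. In particular, $\nu\mapsto m_\nu$ is injective.

\smallskip
(a) Let $\omega\in\RR$. By Proposition~\ref{free}, there are integers
$n_L$ with
\[
  \frac1L\sum_{t=0}^{L-1}(-1)^{f_A(n_L+t)}\cos(2\pi\omega t)
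  \;\ge\;\frac1L\sum_{t=0}^{L-1}|\cos(2\pi\omega t)|-0.02 .
\]
As $|\cos|\ge\cos^2$, the lower limit of the right hand side is at
least $0.48$. Consider the product of the shift on $Y$ and the rotation
by $\omega$ on $\RR/\ZZ$. A limit of averages along the corresponding
pieces of orbits is an invariant measure for which
$(y,s)\mapsto(-1)^{y(0)}e^{2\pi is}$ has a non-zero integral. The same
holds for one of its ergodic components. For this component, the
conditional expectation of $e^{2\pi is}$ given $y$ is a non-zero
eigenfunction. So, every $e^{2\pi i\omega}$ is an eigenvalue of some
ergodic measure on $Y$. Since each measure has only countably many
eigenvalues, there are uncountably many ergodic measures on $Y$, hence
on $\varOmega$. The last assertion follows from (F1).

\smallskip
(b) By Proposition~\ref{free}, $f_A$ has at least $2^{0.99L}$ words of
length $L$. The function $\psi$ depends on finitely many sites, and $A$
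is relatively dense. So, there is an $R$, depending only on the system,
such that each of these words is determined by a patch of radius $L+R$
around a point of $A$ and an offset in $[-R,R]^d$. This gives
$P_\varLambda(N(L+R))\ge(2R+1)^{-d}\,2^{0.99L}$.

\smallskip
(c) By the same count of words, $Y$ has positive topological entropy.
The variational principle provides an ergodic measure $\nu$ of positive
entropy, and such a measure does not have pure point spectrum
\cite{Wal}. Pure point spectrum passes to the action of a subgroup and
to its factors, so $m=m_\nu$ does not have it either. By (F2), there is
a $\varLambda'\in\varOmega$ with autocorrelation $\gamma_m$ along
$[-n,n]^d$, and $\widehat{\gamma_m}$ is not pure point. As
$\varLambda'=u+NA'$ with $A'\in X$, there are $t_n\in\RR^d$ such that
$\varLambda-t_n$ and $\varLambda'$ agree on $[-n,n]^d$. So, $\varLambda$
has autocorrelation $\gamma_m$ along the cubes $t_n+[-n,n]^d$.
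\end{proof}

Uniform patch frequencies exist for regular model sets, with any
locally compact Abelian internal group \cite{Sch}, for linearly
repetitive Delone sets \cite{LP}, and for primitive self-affine tilings
of finite local complexity \cite{Sol}. They are inherited under local
derivation. This has the following consequence.

\begin{coro}
No tiling set of the tile of Theorem~$\ref{main}$ is a regular model
set or is linearly repetitive. None is locally derivable from such a
set, or from a primitive self-affine tiling of finite local complexity.
\hfill\qedsymbol
\end{coro}

\noindent{\bf Remarks.}
(a) The cubes in Theorem~\ref{main}(c) depend on the tiling. We do not
claim that a continuous part appears along every averaging sequence,
or for every invariant measure. \newline
(b) We have made no attempt to keep the tile small or connected, nor
to find the largest growth of $P_\varLambda$ that one tile can enforce.

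\begin{appendix}
\section{The moduli of a seed channel}

This appendix supplies the numbers that were used in \eqref{seed}.

\begin{lemma}\label{moduli}
Let $p\ge5$ be prime and $N\in\NN$. There are pairwise coprime integers
$r_1,r_2,a_1,a_2>1$, all coprime to $pN$, such that
$\langle r_1,r_2\rangle$ contains $2a_1$ and $(p-2)a_2$, but neither
$pa_1$ nor $pa_2$.
\end{lemma}
\begin{proof}
With $t=(2p)!\,N$, put
\[
  r_1=1+(2p-3)t,\qquad r_2=1+t,\qquad a_1=1+(p-1)t,\qquad a_2=1+3t .
\]
These numbers are coprime to $t$. A prime that divides two of them
divides $kt$ for some $0<k<2p$, hence divides $t$, which is impossible.
For $c_1=2$ and $c_2=p-2$, one checks that
$c_\sigma a_\sigma=r_1+(c_\sigma-1)r_2$.

Suppose that $pa_\sigma=ir_1+jr_2$ with $i,j\in\NN_0$. Multiplying by
$c=c_\sigma$, we obtain
\[
  (ci-p)\,r_1=\big(p(c-1)-cj\big)\,r_2 .
\]
Neither side vanishes, as $c\nmid p$. If both are negative, $r_2$
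divides a positive integer that is at most $p$. If both are positive,
$r_1$ divides a positive integer below $p^2$. Both cases contradict
$r_1,r_2>p^2$.
\end{proof}
\end{appendix}

\end{document}
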